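\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{microtype}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\Qb}{\overline{Q}}

\begin{document}
\title[Two arc-disjoint paths in planar digraphs]{Two arc-disjoint paths
  in planar digraphs: NP-completeness and the failure of the redundant
  vertex Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $s_1$, $t_1$, \dots, $s_k$, $t_k$ be vertices of a graph or a
  digraph drawn on a surface.  When $k$ and the surface are fixed, one
  can find in polynomial time vertex-disjoint paths from $s_i$ to
  $t_i$, directed or not, and also undirected edge-disjoint paths.  The
  remaining case, that of arc-disjoint directed paths, has long been
  open, even for two paths in the plane.  We prove that it is
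  NP-complete to decide whether a plane digraph contains arc-disjoint
  paths from $s$ to $t$ and from $t$ to $s$, even if $s$ and $t$ lie on
  the outer face.  We also prove that the redundant vertex Theorem has
  no analogue for this problem: no number of concentric cycles of
  alternating orientations makes their centre redundant.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
Robertson and Seymour~\cite{RoSe95} solved the $k$ disjoint paths
problem in polynomial time for every fixed $k$, both for vertex-disjoint
and for edge-disjoint paths in undirected graphs.  Their algorithm rests
on the redundant vertex Theorem on surfaces~\cite{RoSe88}: a vertex that
is separated from the terminals by enough concentric cycles in a disc
can be deleted.  The number of cycles was made explicit by Geelen, Huynh
and Richter~\cite{GeHuRi18}.  Single exponential bounds were obtained by
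Adler et al.~\cite{AdKoKrLoSaTh17} in the plane and by
Mazoit~\cite{Ma13} on all surfaces.  Recently, Cavallaro et
al.~\cite{CaGoKrThWi26} proved a bound $2^{\mathrm{poly}(k)}$ for the
corresponding threshold in general graphs.

In digraphs, the problem is NP-complete for two paths, by a theorem of
Fortune, Hopcroft and Wyllie~\cite{FoHoWy80}.  On a surface, however,
vertex-disjoint directed paths behave well.  Schrijver~\cite{Sc94} finds
them in polynomial time when $k$ and the surface are fixed.  Cygan,
Marx, Pilipczuk and Pilipczuk~\cite{CyMaPiPi13} showed that the
redundant vertex Theorem holds in planar digraphs provided that the
cycles are directed and alternate in orientation, and they deduced a
fixed-parameter algorithm.

This leaves one case out of four: arc-disjoint paths in digraphs.  The
usual reduction to vertex-disjoint paths destroys the embedding, because
arc-disjoint paths may cross at a vertex.  The complexity of this
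problem in planar digraphs for fixed $k$, and already for $k=2$, is an
open question of Schrijver~\cite{Sc03}.  It is also posed by Naves and
Seb\H{o}~\cite{NaSe09} and in~\cite{CyMaPiPi13}.  To our knowledge, all
earlier hardness results for planar digraphs need an unbounded number of
paths.  M\"uller~\cite{Mu06} and Naves~\cite{Na12} proved
NP-completeness for two terminal pairs, each to be joined by many paths,
and Chitnis~\cite{Ch23} proved that the problem is W[1]-hard with
parameter $k$.  On the positive side, it is tractable for fixed $k$ in
acyclic digraphs~\cite{FoHoWy80} and for Eulerian
instances~\cite{CaKaKr24}.

In this paper, we settle the question: the problem is NP-complete for
two paths in the plane.  The same construction shows that there is no
redundant vertex Theorem for arc-disjoint paths.

We take from~\cite{FoHoWy80} the idea of following one path forwards and
the other one backwards through a chain of switches, each of which can
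obstruct a later part of the paths.  Neither the switch
of~\cite{FoHoWy80} nor the wiring between switches is planar.  We
replace the switch with a planar gadget on seventeen vertices, the
\emph{lock}.  We then fold the chain into rows, so that each row only
visits the locks of the row just below it and never has to cross the
chain.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Statement of the Theorems}
Digraphs are finite.  Paths and cycles in a digraph are directed and do
not repeat vertices.  A \emph{plane} digraph is a digraph drawn in the
plane without crossings.

A \emph{$k$-pattern} in a digraph $D$ is a sequence $\Pi$ of $k$ ordered
pairs $(s_i,t_i)$ of vertices, the \emph{terminals}.  A
\emph{$\Pi$-arc-linkage} consists of pairwise arc-disjoint paths $P_1$,
\dots, $P_k$, where $P_i$ goes from $s_i$ to $t_i$.  A non-terminal
vertex $v$ is \emph{redundant} if deleting it does not change whether a
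$\Pi$-arc-linkage exists.  An arc-linkage for the pattern
$((s,t),(t,s))$ is a \emph{round trip} between $s$ and $t$.  A round
trip exists exactly when some closed directed trail contains both $s$
and $t$.

Our main Theorem is the following.
\begin{theorem}\label{thm:main}
  It is NP-complete to decide whether a plane digraph has a round trip
  between two given vertices $s$ and $t$.  This remains true when $s$
  and $t$ lie on the outer face and all in-degrees and out-degrees are
  at most two.
\end{theorem}

In our instances, each of $s$ and $t$ has one entering and one leaving
arc, so we can split them into four distinct terminals.  We can also add
isolated arcs as further terminal pairs.  Hence, for every fixed $k\geq
2$ and every surface, the $k$ arc-disjoint paths problem is NP-complete
for digraphs embedded in this surface.

We use the directed form of the dartboards of~\cite{Ma13}.  An
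\emph{alternating $\ell$-dartboard} in a plane digraph consists of a
vertex $v$, its \emph{centre}, and of vertex-disjoint cycles $C_1$,
\dots, $C_\ell$ avoiding $v$ such that
\begin{enumerate}[i.]
\item the closed discs $\Delta_i$ bounded by the cycles $C_i$ satisfy
  $v\in\Delta_1\subset\dots\subset\Delta_\ell$;
\item no terminal lies in $\Delta_\ell$;
\item the cycles are alternately clockwise and counterclockwise.
\end{enumerate}
For $k$ vertex-disjoint paths, the centre can be deleted as soon as
$\ell\geq 2^{ck^2}$ for some constant $c$~\cite{CyMaPiPi13}.  For
arc-disjoint paths, no bound exists.

\begin{theorem}\label{thm:dart}
  For every $\ell$, there exist a plane digraph, a $2$-pattern and an
  alternating $\ell$-dartboard whose centre is not redundant.
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From formulas to schemes}
The proof of Theorem~\ref{thm:main} goes through an intermediate problem
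that involves no paths.  We define it in this Section and show that it
is hard.

A \emph{scheme} is a sequence of \emph{rows}, listed from bottom to top,
and each row is a sequence of \emph{cells}, listed from left to right.
A cell has an ordered list of \emph{lower slots} and an ordered list of
\emph{upper slots}.  There are three kinds of cells:
\begin{itemize}
\item a \emph{relay} has one lower slot and one upper slot;
\item a \emph{fork} has no lower slot and two upper slots;
\item a \emph{test} has no upper slot, and its lower slots are
  partitioned into one or more nonempty intervals, its \emph{terms}.
\end{itemize}
The first row has no lower slot and the last row has no upper slot.
Every row but the last has as many upper slots as the next row has lower
slots.  We pair these slots from left to right, and we call each pair a
\emph{link} between the two cells involved.

An \emph{allocation} gives every link to one of its two cells, which
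then \emph{owns} it.  A relay or a fork is \emph{satisfied} if it owns
at least one of its two links.  A test is \emph{satisfied} if it owns
all the links of at least one of its terms.  A scheme is \emph{solvable}
if some allocation satisfies all its cells.

The following Theorem is proved in the next Section.
\begin{theorem}\label{thm:scheme}
  Given a scheme $S$, one can construct in polynomial time a plane
  digraph $D(S)$ with in-degrees and out-degrees at most two, and two
  vertices $s$ and $t$ on its outer face, such that $D(S)$ has a round
  trip between $s$ and $t$ if and only if $S$ is solvable.
\end{theorem}

We first show that it implies our main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  The problem clearly belongs to NP.  We reduce from planar monotone
  3-SAT, which de Berg and Khosravi~\cite{BeKh12} proved to be
  NP-complete.  An instance is a conjunction $F$ of clauses with at most
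  three literals, together with a plane drawing of the incidence graph
  $H$ between variables and clauses.  In this drawing the variables lie
  on a line, the clauses on one side of the line contain only positive
  literals, and those on the other side contain only negative literals.

  Call an edge of $H$ positive or negative according to the literal that
  it represents.  Around each variable, the positive edges are
  consecutive, and so are the negative ones.  By repeatedly removing a
  variable that lacks one of the two signs, together with its clauses,
  we may assume that every variable has edges of both signs.

  A \emph{good orientation} gives each edge of $H$ to one of its ends in
  such a way that every clause receives an edge, and every variable
  receives all its positive edges or all its negative edges.

  \begin{claim}\label{claim:sat}
    The formula $F$ is satisfiable if and only if $H$ has a good
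    orientation.
  \end{claim}
  \begin{proof}[Subproof]
    From a satisfying assignment, give the edges of true literals to
    their clauses and the other edges to their variables.  Conversely,
    from a good orientation, set a variable to true if it receives all
    its negative edges, and to false otherwise.  An edge received by a
    clause then represents a true literal.
  \end{proof}

  Take a straight-line drawing of $H$ with the same embedding.  In a
  small disc around each vertex, bend the edges so that they all reach
  the vertex from below.  We are free to choose which angle at the
  vertex opens upwards, and at a variable we choose an angle between a
  positive and a negative edge.  This takes polynomial time and
  polynomially many bends.  After a perturbation, all vertices and bends
  have distinct heights.

  We define a scheme $S$ with one row for each height at which there is
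  a vertex or a local extremum of an edge.  The cells of this row are
  the points of the drawing at this height:
  \begin{itemize}
  \item a local minimum of an edge is a fork;
  \item a local maximum of an edge is a test with two terms of one slot
    each;
  \item a clause is a test with one term for each incident edge;
  \item a variable is a test with two terms, formed by its positive
    edges and by its negative edges;
  \item any other point is a relay.
  \end{itemize}
  The links of $S$ are the pieces into which the rows cut the edges of
  $H$.

  \begin{claim}\label{claim:alloc}
    The scheme $S$ is solvable if and only if $H$ has a good
    orientation.
  \end{claim}
  \begin{proof}[Subproof]
    Consider an edge of $H$ that is cut into $m$ links.  There are $m-1$
    cells in its interior, and each of them is satisfied exactly when it
    owns one of its two links.  So in a satisfying allocation, at most
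    one end of the edge owns its link on this edge.  Give the edge to
    this end, or to an arbitrary end if there is none.  This orientation
    is good.

    Conversely, take a good orientation.  If an edge is given to its end
    $u$, give each of its links to the cell that is closer to $u$ along
    the edge.  Then $u$ and every interior cell own a link of this edge,
    and all cells are satisfied.
  \end{proof}

  By Claims~\ref{claim:sat} and~\ref{claim:alloc} and by
  Theorem~\ref{thm:scheme}, $F$ is satisfiable if and only if $D(S)$ has
  a round trip between $s$ and $t$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The proof for schemes}
We build $D(S)$ as a chain of gadgets, one for each cell, with one lock
for each link.  Let us first fix some conventions.

Some vertices will be declared \emph{narrow}.  A narrow vertex has two
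entering and two leaving arcs, and its entering arcs are consecutive in
the cyclic order around it.  We forbid the two paths of a round trip to
share a narrow vertex.  This restriction costs nothing.  At the very
end, we replace each narrow vertex $u$ with an arc $u^-u^+$, where $u^-$
takes the entering arcs and $u^+$ the leaving arcs.  This keeps the
digraph plane, and arc-disjointness then enforces the restriction.  Note
that at a point where two directed lines cross, the entering arcs are
consecutive, so such a point may be declared narrow.

In a round trip, we denote by $P$ the path from $s$ to $t$, by $Q$ the
path from $t$ to $s$, and by $\Qb$ the path $Q$ read backwards.  Thus
both $P$ and $\Qb$ start at $s$ and end at $t$, but $P$ moves along the
arcs while $\Qb$ moves against them.  We use the following three rules
constantly.
\begin{enumerate}[i.]
\item Neither of $P$ and $\Qb$ visits a vertex twice.
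\item Neither uses an arc or a narrow vertex of the other.
\item Neither enters a set of non-terminal vertices that it could not
  leave again without breaking the first two rules.
\end{enumerate}
We colour red the arcs intended for $P$ and blue those intended for $Q$.
The colours only serve the description, and either path may use any arc.

The \emph{lock} is the digraph of Figure~\ref{fig:lock}.  Its narrow
vertices are $c_1$, $c_2$, $c_3$, $c_4$, $\alpha$, $\beta$, $e$ and $f$.
Its red arcs are given by
\begin{gather*}
  {}\xrightarrow{r_1}x_1\to c_1\to x_2\to\alpha\to c_2\to x_3\to e\to q,\\
  {}\xrightarrow{r_2}c_4\to\alpha\to x_4\to c_3\to q\to y_1\to y_2
  \xrightarrow{r}{},
\end{gather*}
its blue arcs by
\begin{gather*}
  {}\xleftarrow{b}x_1\leftarrow p\leftarrow c_1\leftarrow x_3\leftarrow
  \beta\leftarrow c_3\leftarrow y_1\leftarrow f\leftarrow z
  \xleftarrow{b_1}{},\\
  p\leftarrow x_2\leftarrow c_2\leftarrow\beta\leftarrow x_4\leftarrow
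  c_4\leftarrow y_2\xleftarrow{b_2}{},
\end{gather*}
and its remaining arcs form the \emph{guest path}
\[
  {}\xrightarrow{g}e\to f\to z\xrightarrow{g'}{}.
\]
The eight named arcs join the lock to the rest of the digraph.  From top
to bottom, we find $b$, $r_1$, $r_2$ on the left side and $b_1$, $b_2$,
$r$ on the right side.  The arcs $g$ and $g'$ are on the top side, and
the blue arc $y_2c_4$ lies on the bottom boundary.  The figure shows
that the lock is plane and that the entering arcs of each narrow vertex
are consecutive.  Table~\ref{tab:moves} lists all possible moves.

\begin{figure}[ht]
  \centering
  \begin{tikzpicture}[x=.72cm,y=.72cm,>=stealth,
    ord/.style={draw,circle,inner sep=0.5pt,minimum size=13pt,
      font=\scriptsize},
    nar/.style={draw,rectangle,fill=black!15,inner sep=0.5pt,
      minimum size=12pt,font=\scriptsize},
    lab/.style={font=\scriptsize,inner sep=1.5pt},
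    RR/.style={->,thick,red!80!black},
    BB/.style={<-,thick,blue,densely dashed},
    GG/.style={->,thick,densely dotted}]
    \node[ord] (x1) at (1,2.5) {$x_1$};
    \node[ord] (p) at (2,1.5) {$p$};
    \node[nar] (c1) at (3,2.5) {$c_1$};
    \node[ord] (x2) at (4,1.5) {$x_2$};
    \node[nar] (al) at (5,0.5) {$\alpha$};
    \node[nar] (c2) at (6,1.5) {$c_2$};
    \node[ord] (x3) at (7,2.5) {$x_3$};
    \node[nar] (be) at (8,1.5) {$\beta$};
    \node[ord] (x4) at (9,0.5) {$x_4$};
    \node[nar] (c3) at (10,1.5) {$c_3$};
    \node[nar] (e) at (10,3.5) {$e$};
    \node[ord] (q) at (11,2.5) {$q$};
    \node[ord] (y1) at (12,1.5) {$y_1$};
    \node[ord] (y2) at (13,0.5) {$y_2$};
    \node[nar] (f) at (12.8,3.5) {$f$};
    \node[ord] (z) at (14.5,3.5) {$z$};
    \node[nar] (c4) at (7,-1) {$c_4$};
    \node[lab] (b) at (-0.4,3.5) {$b$};
    \node[lab] (r1) at (-0.4,1.5) {$r_1$};
    \node[lab] (r2) at (-0.4,0) {$r_2$};
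    \node[lab] (b1) at (15.8,2.4) {$b_1$};
    \node[lab] (b2) at (15.8,1.3) {$b_2$};
    \node[lab] (r) at (15.8,0) {$r$};
    \node[lab] (g) at (9,4.8) {$g$};
    \node[lab] (gp) at (15.5,4.8) {$g'$};
    \foreach \A/\B in {r1/x1,x1/c1,c1/x2,x2/al,al/c2,c2/x3,x3/e,e/q,
      r2/c4,c4/al,al/x4,x4/c3,c3/q,q/y1,y1/y2,y2/r}
      \draw[RR] (\A) -- (\B);
    \foreach \A/\B in {b/x1,x1/p,p/c1,c1/x3,x3/be,be/c3,c3/y1,y1/f,
      z/b1,p/x2,x2/c2,c2/be,be/x4,x4/c4,c4/y2,y2/b2}
      \draw[BB] (\A) -- (\B);
    \draw[BB] (f) to[bend left=35] (z);
    \draw[GG] (g) -- (e);
    \draw[GG] (e) -- (f);
    \draw[GG] (f) to[bend right=35] (z);
    \draw[GG] (z) -- (gp);
  \end{tikzpicture}
  \caption{The lock.  Narrow vertices are squares, red arcs are solid,
    blue arcs are dashed and the guest path is dotted.}
  \label{fig:lock}
\end{figure}

\begin{table}[ht]
  \centering
  \begin{tabular}{c|ll@{\qquad\qquad}c|ll}
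    from & $P$ & $\Qb$ & from & $P$ & $\Qb$\\
    \hline
    $x_1$ & $c_1$, $b$ & $p$, $r_1$ &
    $c_3$ & $q$, $\beta$ & $y_1$, $x_4$\\
    $p$ & $x_1$ & $c_1$, $x_2$ &
    $c_4$ & $\alpha$, $x_4$ & $y_2$, $r_2$\\
    $c_1$ & $x_2$, $p$ & $x_3$, $x_1$ &
    $e$ & $q$, $f$ & $x_3$, $g$\\
    $x_2$ & $\alpha$, $p$ & $c_2$, $c_1$ &
    $q$ & $y_1$ & $e$, $c_3$\\
    $\alpha$ & $c_2$, $x_4$ & $x_2$, $c_4$ &
    $y_1$ & $y_2$, $c_3$ & $f$, $q$\\
    $c_2$ & $x_3$, $x_2$ & $\beta$, $\alpha$ &
    $y_2$ & $r$, $c_4$ & $b_2$, $y_1$\\
    $x_3$ & $e$, $c_1$ & $\beta$, $c_2$ &
    $f$ & $z$, $y_1$ & $z$, $e$\\
    $\beta$ & $x_3$, $c_2$ & $c_3$, $x_4$ &
    $z$ & $g'$, $f$ & $b_1$, $f$\\
    $x_4$ & $c_3$, $\beta$ & $c_4$, $\alpha$ & & &
  \end{tabular}
  \medskip
  \caption{The moves available to $P$ and to $\Qb$ in a lock.}
  \label{tab:moves}
\end{table}

There are two intended ways to cross a lock.  The \emph{open routes} are
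\begin{align*}
  P&:\ r_1,\ x_1,c_1,x_2,\alpha,x_4,c_3,q,y_1,y_2,\ r,&
  \Qb&:\ b,\ x_1,p,x_2,c_2,\beta,x_4,c_4,y_2,\ b_2,
\end{align*}
and the \emph{closed routes} are
\begin{align*}
  P&:\ r_2,\ c_4,\alpha,c_2,x_3,e,q,y_1,y_2,\ r,&
  \Qb&:\ b,\ x_1,p,c_1,x_3,\beta,c_3,y_1,f,z,\ b_1.
\end{align*}
In each pair, the two routes share no arc and no narrow vertex.  The
open routes avoid the guest path, and the closed routes avoid the arc
$y_2c_4$.

The next Lemma is the heart of the proof.  It assumes nothing about the
arcs $g$, $g'$, $r$, $b_1$ and $b_2$, and it shows in particular that
neither path can escape along the guest path.

\begin{lemma}\label{lem:lock}
  Suppose that $P$ enters a lock through $r_1$ or $r_2$, that $\Qb$
  enters it through $b$, and that $\Qb$ does not afterwards use $r_1$ or
  $r_2$.  Follow both paths until they first leave the lock.
  \begin{enumerate}[i.]
  \item If $P$ enters through $r_1$, then both paths follow the open
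    routes.
  \item If $P$ enters through $r_2$, then $P$ follows its closed route,
    and $\Qb$ reaches $\beta$ and follows its closed route from there.
  \end{enumerate}
\end{lemma}
We call the lock \emph{open} in the first case and \emph{closed} in the
second.
\begin{proof}
  In both cases $\Qb$ begins with $x_1$, $p$, and $P$ cannot use $b$.

  Suppose that $P$ enters through $r_1$.  It begins with $x_1$, $c_1$.
  It cannot enter $p$, from which it could only return to $x_1$, so it
  continues with $x_2$, $\alpha$.  Now $\Qb$ must avoid $c_1$ and
  $\alpha$, so it continues with $x_2$, $c_2$, $\beta$.  Then $P$ must
  avoid $c_2$ and $\beta$, so it continues with $x_4$, $c_3$, $q$,
  $y_1$, $y_2$.  Then $\Qb$ must avoid $c_3$, $\alpha$ and $r_2$, so it
  continues with $x_4$, $c_4$, $y_2$.  Finally, $P$ leaves through $r$
  because $c_4$ is on $Q$, and $\Qb$ leaves through $b_2$ because the
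  arc $y_1y_2$ is on $P$.

  Suppose now that $P$ enters through $r_2$, so that $c_4$ is on $P$.
  Let
  \[
    X=\{x_1,p,c_1,x_2,\alpha,c_2,x_3\}.
  \]
  The only moves that take $\Qb$ out of $X$ lead to $r_1$, $c_4$ and
  $\beta$, and the first two are forbidden.  So $\Qb$ reaches $\beta$,
  and it cannot return to $X$ afterwards.  It cannot enter $x_4$ either,
  since from there it could only go to $c_4$ or to $\alpha\in X$.  Hence
  $\Qb$ continues with $c_3$, $y_1$.

  The path $P$ cannot enter $x_4$, because both out-neighbours of $x_4$
  are narrow vertices of $Q$.  So $P$ begins with $c_4$, $\alpha$,
  $c_2$.  It cannot enter $\{x_1,p,c_1,x_2\}$, which it could only leave
  through $b$ or by returning to $\alpha$.  Hence $P$ continues with
  $x_3$, $e$.

  Now $\Qb$ cannot enter $q$, from which it could only go to $e$ or back
  to $c_3$.  So it continues with $f$, $z$ and leaves through $b_1$.
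  Finally, $P$ must avoid $f$ and $c_3$ and cannot return to $c_4$, so
  it continues with $q$, $y_1$, $y_2$ and leaves through $r$.
\end{proof}

We now define the gadgets.  On its left side, each gadget has a blue
arc, which leaves it, above a red arc, which enters it.  On its right
side, it has a blue arc, which enters it, above a red arc, which leaves
it.  The gadget of a cell contains one lock for each upper slot, with
the arcs $g$ and $g'$ on the top side.  It contains one \emph{contact}
for each lower slot; this is a blue arc on the bottom boundary, directed
from right to left.

\smallskip\noindent\emph{Relay.}
Take one lock.  The left red arc of the gadget ends at a new vertex $a$,
which is the tail of $r_1$ and $r_2$.  The right blue arc of the gadget
ends at a new vertex $d$, which is the tail of $b_1$ and $b_2$.  The two
other side arcs of the gadget are $b$ and $r$.  The contact is the arc
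$y_2c_4$.

\smallskip\noindent\emph{Fork.}
Put two copies of the relay gadget side by side and identify the side
arcs that face each other.  We use stars for the right copy, so that
$r=y_2a^*$ and $b^*=x_1^*d$.  Slide $a^*$ to the left of $d$.  The blue
arc $b_2=dy_2$ now runs just above the red arc $r_1^*=a^*x_1^*$.  Make
these two arcs cross twice, at a narrow vertex $w$ and, further to the
right, at an ordinary vertex $w'$.  They become the paths
\[
  a^*\to w\to w'\to x_1^*
  \qquad\text{and}\qquad
  y_2\leftarrow w\leftarrow w'\leftarrow d.
\]
A fork has no contact.

\smallskip\noindent\emph{Test with $m$ terms.}
All lines in this gadget are drawn monotonically, the red ones directed
to the right and the blue ones to the left, and every crossing of two
lines is a vertex.  The red and the blue line first cross, so that the
red one is on top.  The red line then splits, using $m-1$ vertices, into
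parallel lines $R_1$, \dots, $R_m$, numbered from the bottom.

Below them, the blue line goes through $m$ \emph{stages}, numbered from
left to right.  In stage $j$ it splits into an upper and a lower branch,
which merge again at the end of the stage.  The lower branch is a path
made of the contacts of the $j$-th term.  The upper branch crosses
$R_1$, \dots, $R_j$ on its way up and $R_j$, \dots, $R_1$ on its way
down.  Its left crossing with $R_j$ is a narrow vertex $n_j$, and all
other vertices are ordinary.  Note that $n_j$ is the first crossing on
$R_j$.

After the last stage, the red lines merge using $m-1$ vertices, and the
red and the blue line cross once more.

\begin{lemma}\label{lem:gadget}
  Suppose that $P$ and $\Qb$ enter a gadget through its left red arc and
  its left blue arc respectively, and follow them until they first leave
  it.  Then they leave through the right red arc and the right blue arc
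  respectively.  Each lock of the gadget is open or closed, and $\Qb$
  visits the vertex $d$ that follows it.  Moreover,
  \begin{enumerate}[i.]
  \item in a relay, the lock is closed or $Q$ uses the contact;
  \item in a fork, at least one of the two locks is closed;
  \item in a test, $Q$ uses all the contacts of some term.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Consider a relay.  From $a$, the path $P$ takes $r_1$ or $r_2$.  The
  only arc entering $a$ is on $P$, so $\Qb$ never visits $a$ and
  Lemma~\ref{lem:lock} applies.  Then $P$ leaves through $r$, while
  $\Qb$ reaches $d$ and leaves through the only arc entering $d$.  If
  the lock is open, then $Q$ uses $y_2c_4$.

  Consider a fork.  Lemma~\ref{lem:lock} applies to the first lock for
  the same reason, and it leads both paths into the set
  $W=\{a^*,w,w',d\}$.  Only two arcs enter $W$, namely $y_2a^*$, which
  is on $P$, and $b^*=x_1^*d$.  So $\Qb$ leaves $W$ through $b^*$ and
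  never returns to $W$.  In particular it does not afterwards use one of
  the red arcs $w'x_1^*$ and $a^*c_4^*$ that enter the second lock.  The
  path $P$ cannot visit $d$, whose only entering arc is $b^*$, and it
  cannot return to $y_2$.  So it leaves $W$ through one of these two red
  arcs.  Hence Lemma~\ref{lem:lock} applies to the second lock, and the
  paths leave the gadget as in a relay.  If the first lock is open, then
  $\Qb$ visits $w$.  In this case $P$ takes the arc $a^*c_4^*$, and the
  second lock is closed.

  Consider a test.  Apart from the left arcs, which are both in use,
  each path has only one way out, and this is its right arc.  At the
  first crossing, $P$ has to stay on the red line.  It then takes one of
  the lines $R_j$ and reaches $n_j$.  The path $\Qb$ must get from the
  left to the right of the vertical line through $n_j$.  It can only
  move to the right along blue arcs.  The only blue lines that meet this
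  vertical line are the two branches of stage $j$, and the upper one
  meets it at $n_j$, which is on $P$.  So $\Qb$ uses the lower branch.
  Since the inner vertices of this branch have no other arcs, it uses
  all of it.
\end{proof}

\begin{lemma}\label{lem:guest}
  Suppose that $P$ and $\Qb$ have crossed a gadget as in
  Lemma~\ref{lem:gadget}, and that one of them later enters a lock of
  this gadget through $g$ or $g'$.  Then this lock is open, and the path
  runs along the whole guest path.
\end{lemma}
\begin{proof}
  The path $P$ can only enter through $g$, and $\Qb$ only through $g'$.
  If the lock is closed, then $P$ has already visited $e$ and $\Qb$ has
  already visited $z$, so neither is possible.

  Let the lock be open.  The path $P$ has already visited $q$ and $y_1$.
  So from $e$ it must go to $f$, to $z$, and out through $g'$.  The path
  $\Qb$ has already visited $d$, $\beta$ and $c_2$.  So from $z$ it must
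  go to $f$ and then to $e$.  It cannot enter $x_3$, from which it could
  only go to $\beta$ or $c_2$.  Hence it leaves through $g$.
\end{proof}

We can now put the gadgets together.

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
  Draw the rows of $S$ one above the other.  In each row, put the
  gadgets of the cells side by side, in their order, and identify the
  side arcs that face each other.  Gadgets in odd rows are drawn as
  described above, and gadgets in even rows are reflected in a vertical
  line.  (For a test in an even row, we number the terms from right to
  left.)  Thus odd rows are meant to be traversed from left to right,
  and even rows from right to left.

  Join the end of each row to the beginning of the next one with a red
  and a blue line that make a half turn.  These two lines cross once, at
  an ordinary vertex, so that blue is above red in both rows.  Attach
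  $s$ to the two arcs at the beginning of the first row, and $t$ to the
  two arcs at the end of the last row.  We have obtained a single chain
  of gadgets from $s$ to $t$.

  Each link of $S$ corresponds to a lock in some row and to a contact
  $uv$ in the next row.  Delete the arc $uv$, and make $u$ the tail of
  $g$ and $v$ the head of $g'$.  In other words, the contact is rerouted
  along the guest path of the lock.  Between two consecutive rows, the
  locks and the contacts appear in the same order.  Since exactly one of
  the two rows is reflected, guest paths and contacts point in the same
  direction.  So all this can be drawn without crossings.

  We let $D(S)$ be the resulting digraph, in which the narrow vertices
  are finally replaced with arcs.  It is plane, its in-degrees and
  out-degrees are at most two, and $s$ and $t$ are on its outer face.

  \begin{claim}\label{claim:sound}
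    In every round trip, $P$ and $\Qb$ cross all the gadgets in the
    order of the chain, as described in Lemma~\ref{lem:gadget}.  A
    contact is used during the crossing of its gadget only if the lock
    of its link is open.
  \end{claim}
  \begin{proof}[Subproof]
    We argue by induction along the chain.  Both paths start at $s$, so
    they enter the first gadget through its red and its blue arc.  At
    the crossing in a half turn, each path has to stay on its own line,
    because its other option is an arc of the other path.

    Suppose that $P$ and $\Qb$ have crossed all the gadgets before some
    gadget $\Gamma$ and now enter $\Gamma$.  The contacts of $\Gamma$ go
    through locks of the previous row, which both paths have already
    crossed.  By Lemma~\ref{lem:guest}, a path that enters one of these
    locks from $\Gamma$ comes back to $\Gamma$ at the other end of the
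    contact, and it can do so only if the lock is open.  We may
    therefore regard each contact of $\Gamma$ as an arc again, and apply
    Lemma~\ref{lem:gadget} to $\Gamma$, or to its mirror image.
  \end{proof}

  Suppose that $D(S)$ has a round trip.  Give each link to its lower
  cell if its lock is closed, and to its upper cell if its lock is open.
  By Claim~\ref{claim:sound}, a cell owns all its lower links whose
  contacts are used during the crossing of its gadget.  The three
  conclusions of Lemma~\ref{lem:gadget} thus say that every cell is
  satisfied.

  Conversely, suppose that some allocation satisfies all cells.  In the
  lock of each link, take the closed routes if the lower cell owns the
  link, and the open routes otherwise.  We extend these routes through
  each gadget.
  \begin{itemize}
  \item In a relay, the contact is needed only if the lock is open.  The
    relay then does not own its upper link, so it owns its lower link.
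  \item In a fork, $Q$ needs $w$ only if the first lock is open, and $P$
    needs $w$ only if the second lock is open.  These do not both
    happen.
  \item In a test that owns its $j$-th term, $P$ follows $R_j$, while
    $Q$ takes the lower branch in stage $j$ and the upper branch in all
    other stages.
  \end{itemize}
  Every contact that we use belongs to a link owned by its upper cell.
  The corresponding lock is open, so its guest path is free.  We have
  thus found a round trip.
\end{proof}

We finish with the failure of the redundant vertex Theorem.

\begin{proof}[Proof of Theorem~\ref{thm:dart}]
  Let $S$ be the scheme whose first row consists of $\ell+1$ forks,
  whose next $2\ell+1$ rows consist of $2\ell+2$ relays each, and whose
  last row consists of $\ell+1$ tests with two terms of one slot.  Its
  cells and links form disjoint closed loops.  Orienting each loop and
  giving each link to its head shows that $S$ is solvable.  So $D(S)$
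  has a round trip.

  The relay gadgets occupy disjoint rectangles that form an array.
  Choose a square of $(2\ell+1)\times(2\ell+1)$ of them, and let $v$ be
  the vertex $\alpha$ of the central one (in the final digraph, take
  $\alpha^-$).  Both the open and the closed route of $P$ contain
  $\alpha$.  So by Claim~\ref{claim:sound} every round trip contains
  $v$, and $v$ is not redundant.

  The \emph{core} of a relay is its lock minus $c_4$ and $y_2$.  It is
  strongly connected, as the closed walk
  \[
    x_1,c_1,x_2,\alpha,x_4,c_3,q,y_1,c_3,\beta,c_2,x_3,e,f,z,f,
    y_1,c_3,\beta,x_3,c_1,p,x_1
  \]
  shows.  Moreover, the cores of two neighbouring relays are joined in
  both directions by paths inside these two relays.  If the starred
  relay follows the other one in the same row, take $y_1y_2a^*x_1^*$ and
  $x_1^*dz$.  If the starred relay lies just above the other one, take
  $y_1^*y_2^*e$ and $zc_4^*\alpha^*$.

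  The square consists of the central relay and $\ell$ concentric rings
  of relays.  By the previous paragraph, each ring contains a closed
  walk that winds once around $v$, in whichever direction we choose.
  This walk decomposes into cycles, and one of them winds around $v$ in
  the chosen direction.  Choose such a cycle $C_i$ in the $i$-th ring,
  alternating the directions.  These cycles are disjoint.  The relays
  surrounded by the $i$-th ring form a connected subgraph that contains
  $v$ and avoids $C_i$, so they lie inside $C_i$.  Finally, $s$ and $t$
  are on the outer face and not on $C_\ell$.  Hence $v$ is the centre of
  an alternating $\ell$-dartboard.
\end{proof}

\end{document}
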